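# Ground states at the bottom of the spectrum on weakly homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christianson, Marzuola, Metcalfe and Taylor constructed ground states of $-\Delta u+\lambda u=u^p$ on weakly homogeneous spaces for $\lambda>-\delta$, where $\delta$ is the bottom of the spectrum. When $\delta>0$ we reach the endpoint $\lambda=-\delta$: for all subcritical $p\ge3$ with no further geometric hypothesis, and for all subcritical $p$ on homogeneous spaces. An example shows that the general statement fails for $p<7/3$. We also replace their negative-energy condition for energy minimizers by a sharp mass threshold. The main tools are a universal $L^4$ Poincaré–Sobolev inequality and a universal heat kernel bound $Ct^{-3/2}e^{-\delta t}$. The same proof settles the folklore $k^{-3/2}$ conjecture for return probabilities on transitive graphs.

## 1. Introduction

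Throughout, $M$ is a connected, complete, noncompact Riemannian manifold without boundary, of dimension $n\ge2$. It is *weakly homogeneous*: there are a group $G$ of isometries and $D>0$ such that every $G$-orbit meets every ball of radius $D$. Put $2^*=2n/(n-2)$, with $2^*=\infty$ if $n=2$, and
$$\delta=\inf\operatorname{Spec}(-\Delta),\qquad L=-\Delta-\delta,\qquad \mathcal E(u)=\|\nabla u\|_2^2-\delta\|u\|_2^2 .$$
A normal cover of a closed manifold has $\delta>0$ exactly when its deck group is nonamenable [Br].

With $q=p+1$, we study
$$-\Delta u+\lambda u=|u|^{p-1}u \tag{1}$$
through the functionals
$$F_\lambda(u)=\|\nabla u\|_2^2+\lambda\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q .$$
Let $\mathcal I_\beta=\inf\{E(u):u\in H^1(M),\ \|u\|_2^2=\beta\}$.

### Previous results

The main existence theorem of [CMMT], which also allows a boundary, has two parts.

* If $2<q<2^*$ and $\lambda>-\delta$, then $F_\lambda$ has a minimizer subject to $\|u\|_q=1$.
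* If $1<p<1+4/n$ and $\mathcal I_\beta<0$, then $\mathcal I_\beta$ is attained.

At $\lambda=-\delta$ the functional $F_\lambda=\mathcal E$ no longer controls the $L^2$ norm, and even positivity of its infimum is in question. Mancini and Sandeep [MS] settled this case on hyperbolic space. Prescribed-mass problems with a spectral gap are studied on metric trees in [DST] and on hyperbolic space in [Hyp]. I claim nothing new for hyperbolic space.

To my knowledge, sharp linear estimates at the bottom of the spectrum have also required special geometry. Ledrappier and Lim [LL] proved $p_t(x,y)\sim C(x,y)t^{-3/2}e^{-\delta t}$ for the heat kernel on universal covers of closed negatively curved manifolds, following Bougerol's work on symmetric spaces.

For a transient transitive graph with spectral radius $\rho$, a folklore conjecture says that the $k$-step return probability is $O(k^{-3/2}\rho^k)$ [T, Conjecture 1.1]. The general bound recorded in [T] is $o(k^{-1}\rho^k)$. The conjecture was known for amenable graphs, hyperbolic groups [GL, Go], certain products, and graphs with a closed transitive amenable nonunimodular group [T].

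### New results

Say that $M$ is of *amenable type* if $G$ can be chosen closed and amenable. Every homogeneous manifold is of amenable type, because every connected Lie group has a closed cocompact amenable subgroup.

**Theorem 1 (the endpoint).** Let $\delta>0$ and $2<p+1<2^*$. Assume that $p\ge3$, or that $M$ is of amenable type. Then
$$\inf\{F_{-\delta}(u):u\in H^1(M),\ \|u\|_{p+1}=1\}>0,$$
and the infimum is attained by a smooth positive function in the completion $\mathcal H$ of $H^1(M)$ under $\mathcal E^{1/2}$. Consequently (1) has a positive solution if and only if $\lambda\ge-\delta$.

This includes the cubic equation on every weakly homogeneous surface or 3-manifold with $\delta>0$. The completion is needed already on hyperbolic space [MS]. The hypothesis $\delta>0$ cannot be dropped, by scaling on $\mathbb R^n$.

**Theorem 2 (the mass threshold).** Let $1<p<1+4/n$, and define $\beta_*\in[0,\infty)$ by
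$$\beta_*^{(p-1)/2}=\inf_{0\ne u\in H^1}\mathcal R(u),\qquad \mathcal R(u)=\frac{q\,\mathcal E(u)\|u\|_2^{p-1}}{2\|u\|_q^q}.$$

(a) $\mathcal I_\beta$ is not attained for $0<\beta<\beta_*$. For $\beta>\beta_*$ it is attained, and all minimizing sequences are precompact in $H^1$ modulo $G$.

(b) Every energy minimizer solves (1) with $\lambda>-\delta$.

(c) If $\delta>0$, then $\mathcal I_\beta>0$ on an interval to the right of $\beta_*$.

(d) Suppose $\delta>0$, and that $p\ge2$ or $M$ is of amenable type. Then $\beta_*>0$, and $\mathcal I_\beta$ is attained if and only if $\beta\ge\beta_*$.

By (c), the range of masses is strictly larger than in [CMMT] whenever $\delta>0$. Part (b) proves the spectral gap hypothesis assumed in [CMMT, §§3.7–3.8]. Parts (a)–(c) use standard concentration-compactness, as in [DST]. Theorem 1 and part (d) rest on the following estimates.

**Theorem 3.** Let $\delta>0$.

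(a) $p_t(x,y)\le Ct^{-3/2}e^{-\delta t}$ for all $x,y\in M$ and $t\ge1$.

(b) The quantity $\omega(\alpha)=\sup\{\int_{\{|u|\le\alpha\}}|u|^4:u\in H^1,\ \mathcal E(u)\le1\}$ is finite and tends to $0$ as $\alpha\to0$.

(c) For finite $q$ with $4\le q\le2^*$,
$$\|u\|_q^2\le C\,\mathcal E(u)\qquad(u\in H^1(M)). \tag{2}$$

(d) If $M$ is of amenable type, (2) holds for all finite $q$ with $2<q\le2^*$.

The exponent in (a) is optimal, as hyperbolic space shows.

**Corollary 4.** On every connected, locally finite, transient, transitive graph, the $k$-step return probability of simple random walk is $O(k^{-3/2}\rho^k)$.

Some restriction on $p$ is necessary in Theorems 1 and 2(d).

**Theorem 5.** For every $n\ge2$ there is a normal cover $M$ of a closed $n$-manifold, with $\delta>0$, on which (2) fails for $2<q<10/3$, and $\inf\mathcal R=0$ for $1<p<9/5$.

The universal ranges $p\ge3$ and $p\ge2$ are nonempty only for $n=2,3$. Theorem 5 shows that for $n\ge5$ no admissible exponent works on all $M$. In dimensions $n\le4$, I leave open the ranges $7/3\le p<3$ in Theorem 1 and $9/5\le p<2$ in Theorem 2(d).

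### Standard tools

The manifold $M$ has bounded geometry. We use local elliptic theory, the Sobolev and Gagliardo–Nirenberg inequalities for $H^1(M)$, the Brezis–Lieb lemma, and the following facts.

* We have $\int p_t(x,y)\,dy=1$. Also $p_t(x',y)\le C_R\,p_{t+1}(x,y)$ for $t\ge1$ and $d(x,x')\le R$ [LY].
* A positive function with $-\Delta h\ge\mu h$ exists only if $\mu\le\delta$. There is $h_0>0$ with $Lh_0=0$ [Su], and $\nabla\log h_0$ is bounded [CY]. Integration by parts gives
$$\mathcal E(u)=\|\nabla u-u\nabla\log h_0\|_2^2. \tag{3}$$
* *Lions' lemma* [CMMT, Lemma 2.1.2]: if $u_j$ is bounded in $H^1$ and $\sup_x\|u_j\|_{L^2(B(x,1))}\to0$, then $\|u_j\|_q\to0$ for $2<q<2^*$.

Since $\mathcal E(|u|)\le\mathcal E(u)$, it suffices to prove inequalities for real functions.

## 2. Invariant kernels

In Sections 2–4, $X$ is either $M$, or a connected locally finite graph with a transitive automorphism group $G$ and counting measure. Fix $o\in X$. We identify kernels with integral operators, write $P_y=P(\cdot,y)$, and use $P^k$ for operator powers.

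Let $P:X\times X\to(0,\infty)$ be bounded, continuous, symmetric and $G$-invariant. Assume:

* **(P1)** $0\le P\le1$ as an operator on $L^2$.
* **(P2)** $P(x',y)\le H_RP(x,y)$ whenever $d(x,x')\le R$.
* **(P3)** $\int P(x,y)\,dy=b$ for all $x$, where $1<b<\infty$.

**Theorem 6.**

(i) $\sup_{x,y}P^k(x,y)\le Ck^{-3/2}$. In particular the kernel $\Gamma_0=\sum_{k\ge1}P^k$ is bounded.

(ii) The kernel $K(x,y)=\Gamma_0(x,y)^2$ defines a bounded operator on $L^2$, and $\|K1_{\{d>R\}}\|_{2\to2}\to0$ as $R\to\infty$.

(iii) For $f\ge0$ we have $\langle\Gamma_0f,f\rangle\le C\|f\|_{4/3}^2$. Moreover, for every $\varepsilon>0$,
$$\langle\Gamma_0f,f\rangle\le\varepsilon\|f\|_{4/3}^2+C_\varepsilon\|f\|_2^2 .$$

For $0<s\le1$ put
$$Q=\frac P{1+s},\qquad \Gamma=\sum_{k\ge1}Q^k .$$
Then $\Gamma_y=(1+s-P)^{-1}P_y\in L^2$ and $Q\Gamma_y=\Gamma_y-Q_y$. The kernel $\Gamma$ is continuous, satisfies (P2) with the same constants, and increases to $\Gamma_0$ as $s\downarrow0$. **All constants $c,C$ below are independent of $s$.**

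Let $\sigma$ be the spectral measure of $1-P$ for the vector $P_o$. It is supported in $[0,1]$. Set
$$\gamma(s)=\int\frac{d\sigma(t)}{s+t},\qquad \chi(s)=\int\frac{d\sigma(t)}{(s+t)^2},\qquad \tau(s)=\int\frac{d\sigma(t)}{(s+t)^3}.$$
Thus $\gamma'=-\chi$, $\chi'=-2\tau$, $\|\Gamma_o\|_2^2=\chi$, and $\langle\Gamma\Gamma_o,\Gamma_o\rangle\le\tau$.

Write $H=H_D$. Invariance and (P2) give
$$H^{-2}\chi\le\|\Gamma_x\|_2^2\le H^2\chi,\qquad \Gamma(x,y)\le C\gamma,\qquad Q(x,y)\ge c_R\ \text{ if } d(x,y)\le R. \tag{4}$$
For the middle bound, use $\Gamma(x,y)\le P(x,y)+\langle(1+s-P)^{-1}P_x,P_y\rangle$, Cauchy–Schwarz, and $\gamma\ge\|P_o\|_2^2/2$.

**Lemma 7.** $\Gamma(x,z)\Gamma(z,y)\le A\,\Gamma(x,y)$ for all $x,y,z$, where $A=C\gamma(s)$.

*Proof.* Let $B=B(z,1)$ and $F=(1-Q)^{-1}1_B=1_B+\Gamma1_B$. By (4), $F\le C\gamma$. By (P2), the function $h=C'\gamma\,\Gamma_y/\Gamma(z,y)$ dominates $F$ on $B$ if $C'$ is large.

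We have $Qh\le h$ everywhere and $F=QF$ off $B$. Hence $w=(F-h)_+\in L^2$ satisfies $0\le w\le Qw$. Since $\|Q\|<1$, it follows that $w=0$. Finally, $F(x)\ge c\,\Gamma(x,z)$ by (P2). ∎

Let $\theta(z,z')\in[0,\pi/2]$ be the angle between $\Gamma_z$ and $\Gamma_{z'}$ in $L^2$. The hypothesis $b>1$ prevents these vectors from becoming parallel as $s\to0$.

**Lemma 8.** There are $R_1,c>0$ such that $\iint_{B(x,R_1)^2}\sin^2\theta\ge c$ for all $x$ and $s$.

*Proof.* Choose $k$ with $b^k>2H$. Then choose $R$ so that $\nu=P^k(o,\cdot)1_{B(o,R)}$ has integral at least $2H$. Pointwise,
$$0\le\int\nu(z)\Gamma_z\,dz\le P^k\Gamma_o .$$
Taking squared $L^2$ norms, and using (P1) and (4), we get
$$H^{-2}\chi\iint\nu(z)\nu(z')\cos\theta\le\chi .$$
Since $\sin^2\theta\ge1-\cos\theta$, this gives $\iint\nu(z)\nu(z')\sin^2\theta\ge3H^2$. The function $\nu$ is bounded, so the lemma follows by invariance with $R_1=R+D$. ∎

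## 3. Proof of Theorem 6(i)

We prove
$$\chi^3\le C\gamma^2\tau. \tag{5}$$
A differential inequality of this kind underlies the local limit theorems of [GL, Go], where it is derived from hyperbolicity. Here it comes from a flux identity.

Fix $y,w\in X$. Put
$$u=\Gamma_o,\quad v=\Gamma_y,\quad \kappa=\frac{\Gamma(o,w)}{\Gamma(y,w)},\quad U=u+\kappa v,\quad \psi=\frac uU\in[0,1],$$
and let $W(z,z')=u(z)v(z')-u(z')v(z)$. Then
$$\psi(z)-\psi(z')=\frac{\kappa W(z,z')}{U(z)U(z')},\qquad \int Q(z,z')W(z,z')\,dz'=v(z)Q_o(z)-u(z)Q_y(z).$$
The function $Q(z,z')W(z,z')$ is antisymmetric, and it is integrable because $u,v\in L^2$. Therefore
$$\frac\kappa2\iint\frac{Q(z,z')W(z,z')^2}{U(z)U(z')}=\int\psi\,(vQ_o-uQ_y)\le\int vQ_o\le\Gamma(o,y).$$
By Lemma 7 and the choice of $\kappa$, we have $U(z)\Gamma(z,w)\le2A\,\Gamma(o,w)$ for all $z$. Substituting this gives
$$\iint Q(z,z')W(z,z')^2\,\Gamma(z,w)\Gamma(z',w)\,dz\,dz'\le8A^2\,\Gamma(o,y)\Gamma(y,w)\Gamma(w,o). \tag{6}$$

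Integrate (6) in $y$ and $w$. The right side becomes at most $8A^2\tau$. On the left, keep only the pairs with $d(z,z')\le2R_1$. For these, $Q(z,z')\ge c$ and $\int\Gamma(z,w)\Gamma(z',w)\,dw\ge c\chi$, by (4) and (P2). Also
$$\int W(z,z')^2\,dy=\|u(z)\Gamma_{z'}-u(z')\Gamma_z\|_2^2\ge c\chi\,u(z)^2\sin^2\theta(z,z').$$
Finally, Lemma 8 and (P2) give
$$\chi=\int u(x)^2dx\le C\int u(x)^2\Big(\iint_{B(x,R_1)^2}\sin^2\theta\Big)dx\le C\iint_{d(z,z')\le2R_1}u(z)^2\sin^2\theta .$$
This proves (5).

Inequality (5) says that $(1/\chi)'\ge c\,(1/\gamma)'$. Suppose $\gamma(0+)=\infty$. Integrating from $0$ gives $1/\chi\ge c/\gamma$, that is, $-\gamma'\le\gamma/c$. This makes $\gamma$ bounded on $(0,1]$, a contradiction. So $\gamma$ is bounded.

Now (5) gives $(\chi^{-2})'=4\tau/\chi^3\ge c$. Hence $\chi(s)\le Cs^{-1/2}$, and
$$\sigma([0,s])\le4s^2\chi(s)\le Cs^{3/2}.$$
By Cauchy–Schwarz, invariance and (P2),
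$$P^{k+2}(x,y)=\langle P^kP_x,P_y\rangle\le H^2\int(1-t)^k\,d\sigma(t)\le Ck^{-3/2}. \qquad∎$$

## 4. Proof of Theorem 6(ii) and (iii)

Since $\gamma$ is bounded, we now take $A$ in Lemma 7 independent of $s$. We use the principle that pointwise powers of Green functions are again Green functions; see [DMS, Ei]. The version needed here is proved in Step 1.

Put $N(x,y)=\Gamma(x,y)^2/(2A)$. By (4), the function $k=N1$ satisfies $c\chi\le k\le C\chi$, so $N$ is bounded on $L^1$ and $L^2$. By the Schur product theorem it is positive semidefinite. Hence $\Pi=(1+N)^{-1}N$ is a positive semidefinite operator commuting with $G$.

**Step 1: $\Pi$ has a nonnegative kernel.** Fix $w$. Put $h=\Gamma_w$ and $T(z,y)=h(z)Q(z,y)/h(y)$. Then
$$\int T(z,y)\,dz=1-\frac{Q_w(y)}{h(y)}<1 .$$
If $F\in L^1$ and $F\le TF$, then $F_+\le TF_+$, and integration forces $F_+=0$. Thus
$$F\in L^1,\quad(1-T)F\le0\quad\Longrightarrow\quad F\le0. \tag{7}$$

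By Cauchy–Schwarz and $Qh\le h$,
$$h\,Q(\Gamma_y^2/h)\ge(Q\Gamma_y)^2\ge\Gamma_y^2-2\Gamma_yQ_y .$$
Lemma 7 gives $\Gamma(z,y)\le Ah(z)/h(y)$. Dividing the last display by $2A$, we obtain $TN\ge N-T$ as kernels. So $V=T+TN-N$ has a nonnegative kernel, and $1-V=(1-T)(1+N)$ on $L^1$.

Let $f=(1-T)N_w=hQ_w/(2A)\ge0$, and let $\mu_j=\sum_{i<j}V^if$. Then
$$(1-T)\big((1+N)\mu_j-N_w\big)=-V^jf\le0 .$$
By (7), $(1+N)\mu_j\le N_w$. Hence $\mu_j$ increases to a function $\mu\in L^1\cap L^\infty$, which satisfies $(1-V)\mu=f$. Applying (7) with both signs gives
$$(1+N)\mu=N_w .$$

Thus $\Pi$ has the symmetric kernel $\Pi(\cdot,w)=\mu\ge f$. Integrating the last identity gives $\int(1+k)\mu=k(w)$. We conclude that
$$\Pi(x,y)\ge\frac{Q(x,y)^2}{2A},\qquad \Pi k\le k. \tag{8}$$

**Step 2: a uniform spectral gap for $\Pi$.** By (P2), (P3) and invariance, there is $R$ with $\int_{B(x,R)}P(x,y)\,dy\ge(1+b)/2$ for all $x$. Together with (P1), this gives, for real $F\in L^2$,
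$$\frac12\iint_{d\le R}P(x,y)\,(F(x)-F(y))^2\ge\frac{b-1}2\|F\|_2^2 .$$
By (4) and (8), $\Pi(x,y)\ge cP(x,y)$ when $d(x,y)\le R$. For real $\varphi\in L^2$ and $F=\varphi/k$, the inequality $\Pi k\le k$ then yields
$$\|\varphi\|_2^2-\langle\Pi\varphi,\varphi\rangle\ge\frac12\iint\Pi(x,y)k(x)k(y)\,(F(x)-F(y))^2\ge c\chi^2\|F\|_2^2\ge c_0\|\varphi\|_2^2 .$$
So $\|\Pi\|\le1-c_0$, and $N=\sum_{j\ge1}\Pi^j$ is bounded on $L^2$ uniformly in $s$. By monotone convergence, $K$ is bounded on $L^2$.

**Step 3: the tail.** The norm $\|K1_{\{d>R\}}\|$ is nonincreasing in $R$. Suppose it always exceeds some $\varepsilon>0$. By monotone convergence there are sets $E_i=\{a_i<d\le b_i\}$, with $a_{i+1}>b_i+2D$, such that $\|K1_{E_i}\|>\varepsilon$. Given $m$, choose $s$ so small that $\|2AN1_{E_i}\|>\varepsilon$ for all $i\le m$.

Let $S$ be the operator with kernel $1_{\{d\le1\}}$. By (P2), $2AN\le C_1SNS$ pointwise. By Step 2 there is $J$, independent of $s$ and $m$, with $C_1\sum_{j>J}\|S\Pi^jS\|\le\varepsilon/2$. All these kernels are nonnegative. Hence the symmetric invariant kernel
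$$Y=C_1\sum_{j=1}^JS\Pi^jS$$
satisfies $\|Y1_{E_i}\|\ge\varepsilon/2$ for $i\le m$.

For $x\in B(o,D)$ we have $Y(x,\cdot)\le\Psi$, where $\Psi=C_1\sum_{j\le J}S\Pi^j1_{B(o,D+1)}$. By (8), $\Pi^j1\le\sup k/\inf k\le C$, so $\int\Psi\le CJ$. The Schur test and invariance give
$$\frac\varepsilon2\le\int_{a_i-D<d(o,y)\le b_i+D}\Psi(y)\,dy\qquad(i\le m).$$
These shells are disjoint, so $m\varepsilon/2\le CJ$. This is false for large $m$, which proves (ii).

**Step 4.** For any measurable $Z\subset X\times X$ and $f\ge0$, Cauchy–Schwarz gives
$$\iint_Z\Gamma_0(x,y)f(x)f(y)\le\big\langle(K1_Z)f^{2/3},f^{2/3}\big\rangle^{1/2}\int f^{4/3}\le\|K1_Z\|^{1/2}\|f\|_{4/3}^2 .$$
Taking $Z=X\times X$ proves the first bound in (iii). For the second, take $Z=\{d>R\}$ with $R$ large. The remaining kernel $\Gamma_01_{\{d\le R\}}$ is bounded on $L^2$ by the Schur test. ∎

## 5. Proofs of Theorem 3 and Corollary 4

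### Theorem 3(a)–(c)

Let $k_t=e^{\delta t}p_t$ be the kernel of $e^{-tL}$. The function $t\mapsto k_t(x,x)$ is nonincreasing, and $k_t(x,y)^2\le k_t(x,x)k_t(y,y)$. By weak homogeneity, $k_t$ is therefore uniformly bounded for $t\ge1$. Define
$$P=(1+\delta)\int_1^\infty e^{-(1+\delta)(t-1)}e^{-tL}\,dt=\frac{(1+\delta)e^{-L}}{1+\delta+L}.$$
Its kernel is positive, bounded, continuous and invariant. As operators, $e^{-2L}\le P\le1$, which gives (P1). The parabolic Harnack inequality gives (P2). Condition (P3) holds with $b=(1+\delta)e^\delta>1$.

By the functional calculus $e^{-2jL}\le P^j$. Both kernels are continuous, so $k_{2j}(x,x)\le P^j(x,x)\le Cj^{-3/2}$. This proves (a).

Since $0\le1-P\le\min(1,2L)$, the spectral theorem gives
$$\|u-Pu\|_{H^1}^2\le C\mathcal E(u). \tag{9}$$
For $f\in L^2$, Cauchy–Schwarz gives
$$\langle Pu,f\rangle^2\le\langle(1+s-P)u,u\rangle\,\langle P^2(1+s-P)^{-1}f,f\rangle .$$
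The last factor is at most $\langle\Gamma f,f\rangle\le\langle\Gamma_0|f|,|f|\rangle$. Letting $s\to0$,
$$\langle Pu,f\rangle^2\le2\,\mathcal E(u)\,\langle\Gamma_0|f|,|f|\rangle. \tag{10}$$
By Theorem 6(i), (iii) and duality, $\|Pu\|_4^2+\|Pu\|_\infty^2\le C\mathcal E(u)$. With (9) and the embedding $H^1\subset L^q$, this proves (c).

For (b), let $\mathcal E(u)\le1$. Put $f=u^31_{\{|u|\le\alpha\}}$ and $I=\langle u,f\rangle$, which is finite because $u\in L^2$. Then $\|f\|_{4/3}=I^{3/4}$ and $\|f\|_2\le\alpha I^{1/2}$. By (9), (10) and Theorem 6(iii), for every $\varepsilon>0$,
$$I\le\varepsilon I^{3/4}+C_\varepsilon\alpha I^{1/2}.$$
Hence $I\le\max\{(2\varepsilon)^4,(2C_\varepsilon\alpha)^2\}$, which proves (b). ∎

### Theorem 3(d)

Let $G$ be closed and amenable. Consider the functions $\Phi$ that vanish at $o$, have Lipschitz constant at most $\|\nabla\log h_0\|_\infty$, and satisfy
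$$\Delta\Phi+|\nabla\Phi|^2+\delta\le0$$
in distributions. They form a convex set containing $\log(h_0/h_0(o))$. It is compact for locally uniform convergence, by Arzelà–Ascoli and weak lower semicontinuity. The group $G$ acts on it continuously and affinely by $\Phi\mapsto\Phi\circ g^{-1}-\Phi(g^{-1}o)$.

Amenability gives a fixed point $\Phi$. Then $h=e^\Phi$ satisfies $h\circ g=\xi(g)h$ for constants $\xi(g)>0$. If $\xi\equiv1$, then $\Phi$ attains its minimum, which is impossible because $\Delta\Phi\le-\delta<0$. Fix $g_0$ with $\xi(g_0)\ne1$.

Let $\Omega$ be a bounded connected smooth domain containing $B(o,D+1)$ and $B(g_0o,1)$. With left Haar measure, the function $x\mapsto|\{g:x\in g\Omega\}|$ is $G$-invariant. It is bounded above and below, because the action is proper and cocompact. Hence
$$\int_G\int_{g\Omega}F\,dx\,dg\asymp\int_MF\qquad(F\ge0). \tag{11}$$

For $u\in C_c^\infty$, let $a(g)$ be the mean of $(u\circ g)/h$ over $B(o,1)$, and let $e(g)=\|\nabla u-u\nabla\Phi\|_{L^2(g\Omega)}$. The inequality for $\Phi$ gives $\|\nabla u-u\nabla\Phi\|_2^2\le\mathcal E(u)$. With (11), we get $\|e\|_{L^r(G)}\le C\mathcal E(u)^{1/2}$ for $2\le r\le\infty$.

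For finite $r\in[2,2^*]$, the Poincaré and Sobolev inequalities on $\Omega$, applied to $(u\circ g)/h$, give
$$|a(g)-\xi(g_0)^{-1}a(gg_0)|\le Ce(g),\qquad \|u\|_{L^r(g\Omega)}\le C(|a(g)|+e(g)).$$
Right translation by $g_0$ multiplies $L^r(G)$ norms by $m^{1/r}$, for a constant $m>0$. Therefore
$$\big|1-m^{1/r}/\xi(g_0)\big|\,\|a\|_r\le C\mathcal E(u)^{1/2}.$$
By (11), inequality (2) holds with exponent $r$ unless $m^{1/r}=\xi(g_0)$. It fails for $r=2$, by the definition of $\delta$. So $m=\xi(g_0)^2\ne1$, and (2) holds for every such $r>2$. ∎

### Corollary 4

The case $\rho=1$ is classical; see [T, §1.1]. Let $\rho<1$, let $T$ be the transition operator, and put $L=\rho-T\ge0$. Then
$$P=(1+L)^{-1}=\sum_{k\ge0}(1+\rho)^{-k-1}T^k$$
satisfies (P1), and (P3) with $b=1/\rho$. It satisfies (P2) because $TP\le(1+\rho)P$ entrywise.

Put $a_k=\rho^{-k}T^k(o,o)\ge0$. By the spectral theorem, $a_{2m}$ is nonincreasing and $a_{2m+1}\le a_{2m}$. Also $e^{-tL}(o,o)=\mathbb E\,a_Z$, where $Z$ is Poisson with mean $\rho t$. Take $\rho t=m/2$. Then $Z$ is even and at most $2m$ with probability at least $1/4$. Since $e^{-L}\le P$, for large $m$ we get
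$$a_{2m}\le4e^{-tL}(o,o)\le4P^{\lfloor t\rfloor}(o,o)\le Cm^{-3/2}. \qquad∎$$

## 6. Existence of minimizers

### Proof of Theorem 1

By Theorem 3(c) or (d), the infimum $S$ is positive. By (2) and (3), $\mathcal H$ is a Hilbert space of functions, continuously embedded in $L^q\cap H^1_{\rm loc}$.

Let $u_j\ge0$ be a minimizing sequence in $H^1$. There is $\alpha>0$ such that
$$\int_{\{u_j\le2\alpha\}}u_j^q\le\tfrac12\qquad\text{for all }j .$$
For $q\ge4$ this follows from Theorem 3(b). For amenable type it follows from (2) with an exponent in $(2,q)$.

Put $w_j=(u_j-\alpha)_+$. Then $\|w_j\|_q^q\ge2^{-q-1}$, and by (3),
$$\|w_j\|_{H^1}^2\le2\mathcal E(u_j)+C\int_{\{u_j>\alpha\}}u_j^2\le2\mathcal E(u_j)+C\alpha^{2-q}.$$
Apply Lions' lemma to $w_j$, and note that $0\le w_j\le u_j$. After composing with isometries and passing to a subsequence, $u_j$ converges to some $u\ne0$ weakly in $\mathcal H$, strongly in $L^2_{\rm loc}$, and almost everywhere.

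Let $\vartheta=\|u\|_q^q\in(0,1]$. By the Brezis–Lieb lemma,
$$S=\mathcal E(u)+\lim\mathcal E(u_j-u)\ge S\vartheta^{2/q}+S(1-\vartheta)^{2/q}.$$
Since $q>2$, this forces $\vartheta=1$, and $u$ is a minimizer. It solves $Lu=Su^p$. Subcritical elliptic regularity and the strong maximum principle show that it is smooth and positive.

A multiple of $u$ solves (1) with $\lambda=-\delta$. For $\lambda>-\delta$, positive solutions are given by [CMMT]. Conversely, a positive solution satisfies $-\Delta u\ge-\lambda u$, so $\lambda\ge-\delta$. ∎

### Proof of Theorem 2

Put $E_0(u)=\frac12\mathcal E(u)-\frac1q\|u\|_q^q$. Its infimum at mass $\beta$ is $e(\beta)=\mathcal I_\beta-\delta\beta/2$. For $\|u\|_2=1$, the Gagliardo–Nirenberg inequality gives
$$\|u\|_q^q\le C(1+\mathcal E(u))^{n(p-1)/4},\qquad\text{where } n(p-1)/4<1. \tag{12}$$
So $e(\beta)$ is finite, and minimizing sequences are bounded in $H^1$.

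Take $\varphi\in C_c^\infty$ of mass $\beta$ with $\mathcal E(\varphi)$ small. Add $m$ disjoint translates of $m^{-1/2}\varphi$ and let $m\to\infty$. This shows that $e(\beta)\le0$. At mass $\beta$,
$$E_0(u)=\tfrac1q\|u\|_q^q\big(\beta^{-(p-1)/2}\mathcal R(u)-1\big).$$
Hence $e(\beta)<0$ exactly when $\beta>\beta_*$, and there is no minimizer when $\beta<\beta_*$.

*Compactness claim.* A minimizing sequence with $\inf_j\|u_j\|_q>0$ is precompact in $H^1$ modulo $G$.

By Lions' lemma we may assume that $u_j\to u\ne0$ weakly and almost everywhere. If $0<\|v\|_2^2<\beta$, rescaling $v$ to mass $\beta$ shows that $E_0(v)>\|v\|_2^2\,e(\beta)/\beta$. If $\|u\|_2^2<\beta$, the Brezis–Lieb lemma would therefore give
$$e(\beta)=E_0(u)+\lim E_0(u_j-u)>e(\beta).$$
So $u_j\to u$ in $L^2$, and hence in $L^q$. Thus $u$ is a minimizer and the gradient norms converge. This proves the claim. When $e(\beta)<0$ it applies to every minimizing sequence, which proves (a).

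(b) A minimizer satisfies $\mathcal E(u)\le\frac2q\|u\|_q^q$, because $e(\beta)\le0$. Pairing (1) with $u$ gives $(\lambda+\delta)\beta=\|u\|_q^q-\mathcal E(u)>0$.

(c) The function $t\mapsto\inf_{\|u\|_2=1}\big(\frac12\mathcal E(u)-\frac tq\|u\|_q^q\big)$ is finite and concave on $\mathbb R$, hence continuous. It equals $e(\beta)/\beta$ at $t=\beta^{(p-1)/2}$, and it vanishes at $t=\beta_*^{(p-1)/2}$. So $\mathcal I_\beta/\beta\to\delta/2$ as $\beta\downarrow\beta_*$.

(d) We first show that $\|u_j\|_2=1$ and $\varepsilon_j=\mathcal E(u_j)\to0$ imply $\mathcal R(u_j)\to\infty$. For amenable type this follows from $\|u_j\|_q^q\le C\varepsilon_j^{q/2}$.

If $p\ge2$, then $n\le3$ and $3\le q<4$. Split the integral at $|u_j|=\alpha\varepsilon_j^{1/2}$. Cauchy–Schwarz and Theorem 3(b), (c) give
$$\int|u_j|^3\le\omega(\alpha)^{1/2}\varepsilon_j+C\alpha^{-1}\varepsilon_j^{3/2}.$$
Since $\alpha$ is arbitrary, $\int|u_j|^3=o(\varepsilon_j)$. Therefore $\|u_j\|_q^q\le\int|u_j|^3+\int|u_j|^4=o(\varepsilon_j)$, as required.

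Now let $u_j$ be a minimizing sequence for $\mathcal R$ with $\|u_j\|_2=1$. We have just shown that $\mathcal E(u_j)$ is bounded away from $0$. By (12), it is also bounded above, and $\inf\mathcal R>0$. It follows that $\|u_j\|_q$ is bounded above and away from $0$. Thus $\beta_*^{1/2}u_j$ is a minimizing sequence for $e(\beta_*)=0$, and the compactness claim applies. ∎

## 7. Proof of Theorem 5

The construction is a Riemannian version of Cartwright's random walks on free products [Ca].

Take a connected $\mathbb Z^5$-cover of a closed $n$-manifold, and remove the lifts of two disjoint discs. Call the result a *sheet*. Let $\Lambda=\mathbb Z^5*\langle a\rangle$, with $a$ of infinite order. Take one sheet for each coset $x\mathbb Z^5$. Tile the sheets equivariantly by compact cells $C_x$, $x\in\Lambda$, each containing one boundary sphere of each of the two kinds. Join the first sphere of $C_x$ to the second sphere of $C_{xa}$ by a *neck* $[-3,3]\times S^{n-1}$.

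In the resulting manifold $M$, the sheets and necks form a tree. The nonamenable group $\Lambda$ acts freely and cocompactly, so $\delta>0$ for any invariant metric [Br].

Give each neck the smooth metric $dt^2+f(t)^2g_{S^{n-1}}$. Here $f$ is even and nondecreasing in $|t|$, with $f=1$ for $|t|\ge2$ and $f^{n-1}=\eta$ for $|t|\le1$. On the sheets use a fixed invariant metric that joins smoothly to the necks.

Consider a function equal to $1$ on one sheet and falling to $0$ across the thin parts of the adjacent necks. Its energy is $O(\eta)$ per cell. Cutting it off on large cubes of $\mathbb Z^5$ gives $\delta\le C\eta$.

Fix a smooth $\varphi\ge0$ of integral $1$, supported in a small ball inside $C_1$, and let $\varphi_x$ be its translates. For $0\le\mu<\delta$ put
$$u_x=(-\Delta-\mu)^{-1}\varphi_x,\qquad g(x,y)=\langle u_x,\varphi_y\rangle,\qquad g_0(k)=g(1,k)\quad(k\in\mathbb Z^5).$$
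Let $\mathcal E_\mu$ be the quadratic form of $-\Delta-\mu$. In Steps 1–3, $\eta$ is small and constants are independent of $\eta$ and $\mu$.

Comparison with a local Dirichlet problem gives $u_x\ge c$ on $\operatorname{supp}\varphi_x$. Thus $\Delta u_x/u_x$ is uniformly bounded, and Harnack's inequality gives $u_x\asymp g(x,y)$ on $C_y$.

**Step 1: $\|g_0\|_{\ell^2}\le C$.** Convolution by $g_0\ge0$ is bounded on $\ell^2(\mathbb Z^5)$. Testing on large cubes shows that its norm is $m(\mu)=\sum_kg_0(k)$, which is therefore finite. By Harnack's inequality,
$$h=m(\mu)^{-1}\sum_{k\in\mathbb Z^5}u_k$$
is a finite positive $\mathbb Z^5$-invariant supersolution of $-\Delta-\mu$. It satisfies $\langle h,\varphi_k\rangle=1$, and $h\asymp1$ on the *root sheet*, the one indexed by $\mathbb Z^5$.

The number $\langle u,\varphi_k\rangle$ is the mean of $u/h$ for the bounded probability density $h\varphi_k$. So the local Poincaré inequality on the root sheet gives
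$$\mathcal E_\mu(u)\ge\int h^2|\nabla(u/h)|^2\ge c\sum_{|k-k'|=1}\langle u,\varphi_k-\varphi_{k'}\rangle^2 .$$
By duality, $g_0\le C(-\Delta_{\mathbb Z^5})^{-1}$ as quadratic forms. Thus $0\le\widehat{g_0}(\xi)\le C|\xi|^{-2}$, and $|\xi|^{-2}$ is square integrable on $[-\pi,\pi]^5$.

**Step 2: crossing a neck.** Let a neck $\mathcal N$ join $C_v$ to $C_w$. Suppose $x$ lies on the side of $v$, and $y$ on the side of $w$. We claim that
$$g(x,y)\le C_2\,\eta\,g(x,v)\,g(w,y). \tag{13}$$

On $\mathcal N$ we have $(-\Delta-\mu)(10-t^2)\ge2-10\mu>0$. The maximum principle therefore gives
$$\sup_{\mathcal N}u_x\le C\big(g(x,v)+g(x,w)\big). \tag{14}$$
Let $\zeta$ equal $0$ on the side of $v$ and $1$ on the side of $w$, with bounded gradient supported in $\{|t|\le1/2\}$. Since $\zeta\varphi_x=0$,
$$g(x,w)^2=\langle\zeta u_x,\varphi_w\rangle^2\le g(w,w)\,\mathcal E_\mu(\zeta u_x)=g(w,w)\int|\nabla\zeta|^2u_x^2\le C\eta\sup_{\mathcal N}u_x^2 ,$$
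where $g(w,w)\le C$ by Step 1. For small $\eta$, (14) now gives $\sup_{\mathcal N}u_x\le Cg(x,v)$. Symmetrically, $\sup_{\mathcal N}u_y\le Cg(w,y)$.

Green's formula gives
$$g(x,y)=\int\nabla\zeta\cdot(u_x\nabla u_y-u_y\nabla u_x).$$
Caccioppoli's inequality on $\{|t|\le1\}$ gives $\int_{|t|\le1/2}|\nabla u_x|^2\le C\eta\sup_{\mathcal N}u_x^2$, and likewise for $u_y$. Cauchy–Schwarz proves (13).

**Step 3: summing over the tree.** Each nonroot sheet is attached by a neck from one of its cells $C_w$ to a cell $C_v$ of its parent sheet. Define $U$ on $\ell^2(\Lambda)$ by
$$(UF)(wk)=C_2\,\eta\,g_0(k)F(v)\qquad(k\in\mathbb Z^5),$$
with $UF=0$ on the root sheet. Each $v$ occurs for at most two sheets. By Step 1, $\|U\|\le1/2$ for small $\eta$.

Let $g_0$ also denote convolution within each sheet. Apply (13) at each neck on the path between two cells. This path first goes toward the root and then away from it, so entrywise
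$$g\le(1-U)^{-1}g_0(1-U^*)^{-1}.$$
Hence $\|g\|_{\ell^2\to\ell^2}\le4m(\mu)$.

The identity of $\Lambda$, together with the vertices in the branches attached to $C_1$, forms a fundamental set for the action of $\mathbb Z^5$ on $\Lambda$. On this set, (13) gives $\langle h,\varphi_x\rangle\le\big((1-U)^{-1}1_{\{1\}}\big)(x)$, and the right side has $\ell^2$ norm at most $2$. By Harnack's inequality and (14),
$$\int_{\mathbb Z^5\backslash M}h^2\le C. \tag{15}$$

**Step 4: $m(\mu)\to\infty$ as $\mu\uparrow\delta$.** Fix a small $\eta$ from now on. The function $m$ is increasing. If it were bounded, Step 3 would give $\sum_x\langle u,\varphi_x\rangle^2\le C\mathcal E(u)$. By (3) and the local Poincaré inequality for $u/h_0$,
$$\|u\|_2^2\le C\Big(\mathcal E(u)+\sum_x\langle u,\varphi_x\rangle^2\Big).$$
Together these give $\|u\|_2^2\le C\mathcal E(u)$, contradicting the definition of $\delta$.

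**Step 5: test functions.** Choose a Lipschitz $\mathbb Z^5$-equivariant map $\pi$ from the root sheet to $\mathbb R^5$ that is constant on each boundary sphere. Extend it by constants on the branches. Fix $\psi\in C_c^\infty(\mathbb R^5)$ equal to $1$ near $0$.

For large $\ell$, choose $\mu$ with $m(\mu)\ge\ell^2$. Put $\psi_\ell=\psi(\pi/\ell)$ and $v_\ell=h\psi_\ell$. By (15) and Caccioppoli's inequality, $v_\ell\in H^1(M)$. Moreover,
$$\mathcal E(v_\ell)\le\mathcal E_\mu(v_\ell)=\int h^2|\nabla\psi_\ell|^2+\frac1{m(\mu)}\sum_{k\in\mathbb Z^5}\int\psi_\ell^2\,h\,\varphi_k\le C\ell^3 ,$$
while $\|v_\ell\|_2^2\le C\ell^5$ and $\|v_\ell\|_q^q\ge c\ell^5$. Hence
$$\frac{\mathcal E(v_\ell)}{\|v_\ell\|_q^2}\le C\ell^{\,3-10/q},\qquad \mathcal R(v_\ell)\le C\ell^{\,5(p-1)/2-2}.$$
The first bound tends to $0$ when $q<10/3$, and the second when $p<9/5$. ∎
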